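\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cost}{\mathfrak c}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Dense orbits and instability of plane waves]{Dense orbits and the instability of plane wave solutions to the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55, 37K45}
\keywords{Quasi-ergodic hypothesis, plane waves, nonlinear Schr\"odinger equation}

\begin{abstract}
On a Baire generic rectangular two-torus, the defocusing cubic Schr\"odinger equation is topologically transitive on every sphere of $L^2$ below an explicit mass, and it has orbits that are dense in their sphere. On the same tori, a plane wave of any amplitude can be completely destroyed by a perturbation of arbitrarily small mass.
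\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\T^2=(\R/2\pi\Z)^2$ carry its normalized measure. We study the equation
\begin{align}\label{nls}
i\partial_t\psi=-\Delta_\gamma\psi+|\psi|^2\psi,\qquad \Delta_\gamma=\partial_{x_1}^2+\gamma^2\partial_{x_2}^2,
\end{align}
that is, the defocusing cubic NLS on a rectangular torus of aspect ratio $\gamma\ge1$. Smooth solutions are global and conserve the mass $M(\psi)=\|\psi\|_{L^2}^2$. The simplest of them are the plane waves, with data $\varrho e^{ik\cdot x}$. We ask how much of the phase space can be reached from a small neighborhood of a plane wave, or of any other state.

The conservation laws make plane waves orbitally stable in $H^1$. For almost every mass and large $s$, Faou, Gauckler and Lubich \cite{FGL} proved that a perturbation of size $\varepsilon$ in $H^s$ stays of that size for a time $\varepsilon^{-K}$. Wilson \cite{W} extended this to all nonlinearities $|\psi|^{2p}\psi$, and Bambusi, Feola and Montalto \cite{BFM} treated general flat tori.

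Instability is known for $s<0$ by Carles, Dumas and Sparber \cite{CDS}, and for $0<s<1$ by Hani \cite{H}, who used the cascade of \cite{CKSTT}. See \cite{GHHMP} for finite gap tori and \cite{GG} for growth of norms on irrational tori. Recently Chen \cite{C} constructed solutions on the square torus whose $H^s$ norm tends to infinity, for each $s>1$. When $s\ge2$ they can start arbitrarily near any plane wave. In all these results with $s>0$, the norm grows because a very small amount of mass moves. The plane wave itself survives.

The strongest instability compatible with the conservation of mass would be a dense orbit on a sphere of $L^2$. This is the quasi-ergodic hypothesis of Ehrenfest (see \cite{He} for its finite dimensional form), posed in the symplectic phase space of \eqref{nls}. It is false on the circle, where the actions are continuous on $L^2$ \cite{GK}. We prove it for generic two dimensional tori.

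\begin{theorem}\label{main}
There is a dense $G_\delta$ set $\mathcal G\subset[1,\infty)$ such that the following holds for every $\gamma\in\mathcal G$.
\begin{enumerate}
\item If $f,g\in L^2(\T^2)$, $M(f)=M(g)<1/3$ and $\varepsilon>0$, there are a smooth solution $\psi$ of \eqref{nls} and a time $T>0$ with
\[
\|\psi(0)-f\|_{L^2}<\varepsilon,\qquad \|\psi(T)-g\|_{L^2}<\varepsilon .
\]
\item There is an $L^2$-dense subset of the ball $\{M<1/3\}$ each of whose elements is the datum of a solution $\psi\in C([0,\infty);L^2)\cap L^4_{\rm loc}([0,\infty)\times\T^2)$ with forward orbit dense in the sphere $\{M=M(\psi(0))\}$. These solutions are limits of smooth solutions, in both norms, on every bounded time interval.
\end{enumerate}
\end{theorem}

In particular, every $L^2$-continuous conserved quantity is a function of the mass on that ball. Without any restriction on the mass we obtain the following.

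\begin{theorem}\label{main2}
Let $\gamma\in\mathcal G$, $f\in L^2(\T^2)$ and $\varepsilon,R>0$. There are a smooth solution of \eqref{nls} and $T>0$ such that
\[
\|\psi(0)-f\|_{L^2}<\varepsilon,\qquad \sum_{|k|\le R}|\widehat\psi(T,k)|^2<\varepsilon .
\]
Thus every nonzero plane wave is orbitally unstable in $L^2$.
\end{theorem}

We know of no earlier transitivity theorem for an autonomous nonlinear Schr\"odinger equation. The result has limits. The set $\mathcal G$ comes from Baire's theorem, and we say nothing about $\gamma=1$ or about Lebesgue almost every $\gamma$. We have no bound on $T$. We do not claim uniqueness in the class of part (2); for the Cauchy theory in $H^s$, $s>0$, on the square torus see \cite{HK}.

The idea is to use waves of very high frequency and small mass as a refrigerator. Near a rational $\gamma$, such waves can be arranged to obey a prescribed resonant system coupled to the low modes (Section \ref{sec.red}). We choose a system that absorbs only at temporal frequencies above a large number $\lambda_0$. Each unit of mass that it absorbs carries energy at least $\lambda_0$, so a device of mass $O(1/\lambda_0)$ never saturates. An entropy estimate and a Liouville theorem then force the low modes toward a standing wave (Section \ref{sec.dyn}). For mass below $1/3$, the only standing wave at which this process can end is the constant. Reversing time leads from the constant to any target.

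Several ingredients have precedents. Resonant approximation in the Wiener algebra is as in \cite{CKSTT,CDS}, and irrational tori were approached through rational ones in \cite{GG}. The entropy estimate is a localized trace formula for a Dirac operator, in the spirit of Deift and Killip \cite{DK}. Joining two states by stabilization, local control and time reversal is a familiar strategy in control theory \cite{DGL}. Here there is no external control, since all forces are produced by the solution itself.

\section{Functional Setting}

Until the last part of Section \ref{sec.con}, $\gamma$ is a fixed rational number and $\Delta=\Delta_\gamma$. We index Fourier coefficients by $\xi=k_1+i\gamma k_2$, which ranges over a lattice $\Lambda\subset\mathbb Q(i)$. The character $e^{ik\cdot x}$ is written $e_\xi$, so $-\Delta e_\xi=|\xi|^2e_\xi$, and $\xi\cdot\xi'=\re(\xi\bar\xi')$. The norm of $H^s$ is $\|\cdot\|_s$, and $\mathcal A$ is the Wiener algebra, with norm $\sum|u_\xi|$.

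After a gauge transformation, \eqref{nls} reads
\begin{align}\label{wick}
i\partial_tu=-\Delta u+\cN(u),\qquad \cN(u)=(|u|^2-2M(u))u .
\end{align}
Its energy is $E(u)=\sum|\xi|^2|u_\xi|^2+\frac12\int|u|^4$. A \emph{standing wave} is a function $\phi\neq0$ in $H^1$ such that $e^{-i\omega t}\phi$ solves \eqref{wick} for some real $\omega$. By elliptic regularity, the standing waves with bounded energy and with mass in a compact subset of $(0,\infty)$ form a compact subset of $C^\infty$.

On bounded subsets of $H^1$, the Sobolev product rule gives
\begin{align}\label{prod}
\|\cN(u)-\cN(v)\|_{s'}\le C\|u-v\|_s,\qquad 0\le s'<s\le1 .
\end{align}
Bourgain's estimate $\|e^{it\Delta}f\|_{L^4([0,1]\times\T^2)}\le C_\epsilon\|f\|_\epsilon$, valid for every $\epsilon>0$ \cite{B}, and Sobolev embedding give, on intervals of length at most one,
\begin{align}\label{str}
\|w\|_{L^4_tL^\infty_x}\le C\big(\|w\|_{L^\infty_tH^{3/5}}+\|(i\partial_t+\Delta)w\|_{L^1_tH^{3/5}}\big).
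\end{align}
Suppose that $u,v$ solve \eqref{wick} with added forces $F,F'$, and that these four functions are bounded in $L^\infty_tH^1$. By \eqref{prod}, \eqref{str} and Gronwall's inequality, on bounded intervals
\begin{align}\label{stab}
\|u-v\|_{L^\infty_tL^2}\le C\big(\|u(0)-v(0)\|_0+\|F-F'\|_{L^1_tL^2}\big).
\end{align}

We write a bounded function of time as $g=\int e^{-i\lambda t}\widehat g(\lambda)\,d\lambda$ in the sense of distributions, and call the support of $\widehat g$ its \emph{spectrum}. The following Liouville theorem is proved in Appendix \ref{appA}.

\begin{theorem}\label{liou}
Let $u\in L^\infty(\R;H^1)\cap C(\R;L^2)$ be a nonzero solution of \eqref{wick} whose spectrum is bounded above. Then $u=e^{-i\omega t}\phi$ for a standing wave $\phi$.
\end{theorem}

\section{Resonant Reduction}\label{sec.red}

\subsection{Networks}

We call the coefficients $u_\xi$ the \emph{low modes}, and give $u_\xi$ the frequency $|\xi|^2$.

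\begin{definition}
A \emph{network} is built from the low modes by adding finitely many stars, one after another. A \emph{star} consists of a new mode $y$, its \emph{hub}, and of an at most countable set of modes $z$ already present, its \emph{spokes}. Each spoke defines a \emph{channel}, made of the \emph{base pair} $(z,y)$ and of a \emph{load}. The load is one of the following:
\begin{itemize}
\item finitely many disjoint pairs $(a,a')$ of new modes;
\item a \emph{gas}, that is, an unknown $b\in L^2(X)$, where $X$ is a finite disjoint union of intervals, with a continuous frequency function $\nu:X\to\R$.
\end{itemize}
Only finitely many loads are of the first kind. The new modes are called \emph{high}, and each high mode $z$ has a frequency $\nu_z\in\R$.
\end{definition}

For a channel with base $(z,y)$, put $G=\sum aa'$ or $G=\int b^2$, and $\Psi=zy+G$. The equations of the network are
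\begin{align}\label{net}
i\dot z=\nu_zz+\cN_z+2\sum_{(z,z')}(\Psi-zz')\bar z',\qquad i\dot b=\nu b+2\Psi\bar b .
\end{align}
Here $\cN_z=\cN(u)_\xi$ if $z=u_\xi$, and $\cN_z=-|z|^2z$ if $z$ is high. The sum runs over all base or load pairs containing $z$, and $\Psi$ refers to the channel of the pair.

Solutions are continuous curves with $u\in\mathcal A$ and with the gases in the $\ell^2$ sum of the spaces $L^2(X)$. The nonlinearity is locally Lipschitz in this space. The \emph{high mass} is
\[
h=\sum_{\rm high}|z|^2+2\sum_{\rm gases}\|b\|_{L^2}^2,
\]
and $M_{\rm tot}=M(u)+h$ is conserved. If there are finitely many channels and the functions $\nu$ are bounded, then smooth solutions also conserve
\begin{align}\label{ham}
\mathcal H={}&E(u)-M(u)^2+\sum_{\rm high}\Big(\nu_z|z|^2-\frac{|z|^4}2\Big)+2\sum_{\rm gases}\int\nu|b|^2\\
&+2\sum_{\rm channels}\Big(|\Psi|^2-\sum_{\rm pairs}|zz'|^2\Big).\nonumber
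\end{align}

\subsection{Nonresonance Condition}

Let $\gamma_N=\gamma\sqrt{1+N^{-2}}$. The symbol of $-\Delta_{\gamma_N}$ is $\Omega_N(\xi)=|\xi|^2+N^{-2}(\im\xi)^2$. At frequencies of size $N$, the second term lets us prescribe real detunings.

\begin{lemma}\label{arith}
Consider a network without gases. After an arbitrarily small change of the frequencies of its load modes, there are points $K_z=K_z(N)\in\Lambda$ of size $O(N)$, with $K_z=\xi$ for $z=u_\xi$, that have the following properties as $N\to\infty$. Put $\vartheta_z=\Omega_N(K_z)-\nu_z$.
\begin{itemize}
\item[(a)] $|K_z-K_{z'}|\to\infty$ if $z\ne z'$ are not both low.
\item[(b)] The sum $K_z+K_{z'}$ is the same for all pairs of a channel. So is $\vartheta_z+\vartheta_{z'}$, up to $o(1)$.
\item[(c)] Let $z_1,z_2,z_3$ be modes, not all low, with $z_2\ne z_1,z_3$. Then
\[
|(K_{z_1}-K_{z_2})\cdot(K_{z_3}-K_{z_2})|\to\infty,
\]
unless $\{z_1,z_3\}$ is a pair of some channel and $z_2$ belongs to another pair of that channel.
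\end{itemize}
\end{lemma}

\begin{proof}
We construct $K_z=NX_z+O(1)$ star by star, with $X_z=0$ for low modes. The real and imaginary parts of the numbers $X_y$, for all hubs $y$, will be algebraically independent over $\mathbb Q$. A load pair with base $(z,y)$ is placed at
\begin{align}\label{circle}
K_a,\ K_{a'}=\tfrac12(K_z+K_y)\pm\tfrac12\zeta(K_z-K_y),
\end{align}
where $\zeta\in\mathbb Q(i)$ has modulus one. Its detuning $\Omega_N(K_a)+\Omega_N(K_{a'})-\Omega_N(K_z)-\Omega_N(K_y)$ converges to
\[
\tfrac12\big((\im\zeta d)^2-(\im d)^2\big),\qquad d=X_z-X_y .
\]
Take $X_y$ large, with argument near $\pi/4$. Then there is an arc of values of $\zeta$ on which this limit is as close as we wish to $\nu_a+\nu_{a'}-\nu_z-\nu_y$. A small change of $\nu_a$ gives (b).

To obtain lattice points, fix an integer $D$ with $D\Lambda\subset\Z[i]$ and $D\Z[i]\subset\Lambda$. Take $\zeta=\bar w/w$, where $w\in\Z[i]$ is congruent to $1$ modulo $2D^2$ and modulo all earlier choices of $w$. Such ratios are dense in the circle. By the Chinese remainder theorem, we can choose $K_y=NX_y+O(1)$ in $D\Z[i]$ so that $w$ divides $D(K_z-K_y)$ for every load pair of the star. Then
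\[
K_a-K_z=\frac{\bar w-w}{2D}\,\frac{D(K_z-K_y)}w\in\Lambda,
\]
so both points \eqref{circle} lie in $\Lambda$.

Each $X_z$ is a linear form over $\mathbb Q(i)$ in the variables $X_y$. Regard these forms as points of a complex vector space. A new hub lies outside the span of the older points, and its loads lie on the complex lines joining it to its spokes. Each such line meets the old span only at the spoke. When we add a load pair, we exclude finitely many values of $\zeta$, so that the new points are distinct from the existing ones and lie on no other line through two existing points. By induction, any three distinct collinear points lie on the line of a channel, hence on its circle \eqref{circle}. Distinctness gives (a).

Suppose that the product in (c) does not tend to infinity, and write $X_j=X_{z_j}$. Then $(X_1-X_2)\cdot(X_3-X_2)=0$. If $X_1=X_2$, then $z_1$ and $z_2$ are low, and the product equals $N(\xi_1-\xi_2)\cdot X_3+O(1)$. This tends to infinity by algebraic independence. The case $X_3=X_2$ is the same. So the three points are distinct, and $\re\big((X_1-X_2)\overline{(X_3-X_2)}\big)$ vanishes identically in the hub variables. The two forms are therefore proportional, with imaginary ratio. Thus the three points lie on one circle, and $X_1,X_3$ are antipodal.

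If the spoke of this circle is high, we are in the exceptional case of (c). Otherwise the circle is shared by all channels with base $(u_\xi,y)$, where we allow an empty load for those $\xi$ that are not spokes. Let $\{z_1,z_3\}$ belong to the channel of $\xi$. The case $z_2=y$ is exceptional. If $z_2\ne y$ belongs to the channel of $\xi'$, the product equals
\[
(\xi-K_{z_2})\cdot(K_y-K_{z_2})=(\xi-\xi')\cdot(K_y-K_{z_2}),
\]
which tends to infinity unless $\xi=\xi'$.
\end{proof}

\subsection{Approximation Theorem}

\begin{theorem}\label{approx}
Let a solution of a network be given on $[0,T]$, with $u(0)$ smooth, and let $\varepsilon>0$. There are $\gamma'\in(\gamma,\gamma+\varepsilon)$ and a smooth solution $\psi=e^{-2iM_{\rm tot}t}(u+r)$ of \eqref{nls} with parameter $\gamma'$ such that, for $0\le t\le T$,
\[
\|r(t)\|_{L^2}^2\le h(t)+\varepsilon,\qquad \int_0^t\|r\|_{L^4}^4\le C\int_0^th^2+\varepsilon .
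\]
The constant $C$ is absolute.
\end{theorem}

\begin{proof}
We first remove the gases. Discard all but finitely many of them, and approximate $\nu$ and $b(0)$ by step functions, the latter of bounded support. The linear groups converge strongly, so the solutions converge on $[0,T]$. Cut the steps into intervals of small length $\ell$, and replace each interval by a pair $a=a'=\sqrt\ell\,b$. The equation for this pair differs from the gas equation only by the term $-3\ell|b|^2a$, which disappears as $\ell\to0$. We may therefore assume that there are no gases and that Lemma \ref{arith} applies.

Let $U=\sum_zz(t)e^{-i\vartheta_zt}e_{K_z}$, summed over all modes. It is bounded in $\mathcal A$ uniformly in $N$. Expand $|U|^2U$ as a sum over triples of modes. The triples with $z_2=z_1$ or $z_2=z_3$ give $2M_{\rm tot}U$ and the terms $-|z|^2z$. With the other low triples and the exceptional triples of (c), these terms reproduce the nonlinearity of \eqref{net}, up to factors $e^{io(1)t}$.

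For each remaining triple, the temporal frequency differs from $\Omega_N(K_{z_1}-K_{z_2}+K_{z_3})$ by $-2(K_{z_1}-K_{z_2})\cdot(K_{z_3}-K_{z_2})+O(1)$. Its Duhamel integral therefore tends to zero uniformly on $[0,T]$, by the Riemann--Lebesgue lemma. The sum over triples converges absolutely, uniformly in $N$ and $t$.

Thus $e^{-2iM_{\rm tot}t}U$ satisfies the integral form of \eqref{nls}, with parameter $\gamma_N$, up to $o(1)$ in $C([0,T];\mathcal A)$. By Gronwall's inequality it differs by $o(1)$ from the solution with the same datum.

Let $U^h$ be the part of $U$ formed by the high modes. By (a), $\|U^h\|_{L^2}^2=h$ for large $N$. By (b) and (c), $\int_0^t\|U^h\|_{L^4}^4$ is at most $\int_0^t(2h^2+4\sum|\Psi^h|^2)+o(1)$, where $\Psi^h$ is $\Psi$ with the low modes set to zero. The base pairs are distinct and the load pairs are disjoint, so $\sum|\Psi^h|^2\le Ch^2$.
\end{proof}

\subsection{Removal of Forces}

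We now show that small forces can be generated exactly by additional stars. For a function of time put
\[
\|F\|_*=\inf_{\omega\in\R}\|e^{i\omega t}F\|_{H^1(\R)},\qquad |F|_J=\|F\|_{L^1(J)}+\|F\|_{L^\infty(J)} .
\]

\begin{lemma}\label{moment}
There is $\theta_0>0$ with the following property. Let $\Psi$ be continuous with $|\Psi|_\R\le\theta_0$, and let $G\in H^1(\R)$. Then there is a gas that solves $i\dot b=\nu b+2\Psi\bar b$ and satisfies $\int b^2=G$ and $\|b\|_{L^2}^2\le C\|G\|_*$ at all times.
\end{lemma}

\begin{proof}
Multiplying $\Psi$ and $G$ by $e^{i\omega t}$ amounts to shifting $\nu$, so it suffices to prove the bound with $\|G\|_{H^1}$. Take $X=\R$ and $\nu(\lambda)=\lambda/2$. The functions $c=b^2$ and $n=|b|^2$ solve
\[
i\dot c=\lambda c+4\Psi n,\qquad \dot n=4\im(\Psi\bar c).
\]
Iterating this linear system from $t=0$ gives
\[
\int c(t,\lambda)\,d\lambda=\int e^{-i\lambda t}c_0\,d\lambda+\mathcal T(c_0,n_0)(t).
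\]
The part of $\mathcal T$ of degree $j\ge1$ is a combination, with total coefficient at most $C^j$, of integrals
\[
\int_0^t\int_0^{s_1}\!\!\cdots\int_0^{s_{j-1}}\Psi^{\pm}(s_1)\cdots\Psi^\pm(s_j)\,g(t+l(s))\,ds_j\cdots ds_1 .
\]
Here $\Psi^\pm$ is $\Psi$ or $\bar\Psi$, $l$ is linear, and $g$ is the Fourier transform of $c_0$, $\bar c_0$ or $n_0$. By Minkowski's inequality, such an integral has $L^2_t$ norm at most $\theta_0^j\|g\|_{L^2}$. Its derivative consists of a similar integral with $g'$ and a boundary term bounded by $|\Psi(t)|\theta_0^{j-1}\|g\|_{L^\infty}$. Hence
\[
\|\mathcal T(c_0,n_0)\|_{H^1}\le C\theta_0\big(\|\langle\lambda\rangle c_0\|_{L^2}+\|\langle\lambda\rangle n_0\|_{L^2}\big).
\]
For small $\theta_0$, the equation $\int e^{-i\lambda t}c_0\,d\lambda=G-\mathcal T(c_0,|c_0|)$ is solved by contraction, with $\|\langle\lambda\rangle c_0\|_{L^2}\le C\|G\|_{H^1}$. Let $b(0)$ be a measurable square root of $c_0$. The bound follows from the Cauchy--Schwarz inequality at $t=0$, and from Gronwall's inequality at other times.
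\end{proof}

\begin{lemma}\label{force}
There are $\theta,C>0$ with the following property. Suppose that \eqref{net} holds with forces $F_j$ added to the equations of distinct modes $z_j$. Let the forces be supported in a compact interval $J$, and let the $z_j$ be defined on the unit neighborhood $J'$ of $J$. Put $\cF=\sum\|F_j\|_*<\infty$ and $S=\sum F_j\bar z_j$. Assume that for some $c\in(0,\theta]$
\begin{align}\label{hyp}
|S|_{J'}\le\theta c^2,\qquad c\,|z_j|_{J'}+c^{-1}|F_j|_{J'}\le\theta\quad\text{for all }j.
\end{align}
Then the forces can be replaced by new stars, without changing the existing unknowns. The new unknowns are defined on $\R$, and their mass is at most $C(c^{1/4}+\cF/c)$. In each new channel whose spoke is some $z_j$, both $y$ and $G$ vanish outside $J'$.

In particular, if the length of $J$ and $\sup|z_j|$ are at most $B$, and $\cF$ is small in terms of $B$, then the added mass is at most $C\cF^{1/12}$.
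\end{lemma}

\begin{proof}
Solve $i\dot Y=-|Y|^2Y+S/\bar Y$ with $Y(0)=c$. Since $\big||Y|^2-c^2\big|\le2\|S\|_{L^1}$, the solution is global, $|Y|$ is comparable to $c$, and $|\dot Y|\le|Y|$. Let $\chi$ be a cutoff equal to one on $J$ and supported in $J'$. Add a star with spokes $z_j$ and with hub $y=\chi Y$, of frequency zero. Put
\[
G_j=\frac{F_j}{2\bar Y},\qquad \Psi_j=z_jy+G_j .
\]
By \eqref{hyp} and Lemma \ref{moment}, the $G_j$ are produced by gases of total mass at most $C\cF/c$. The new term in the equation of $z_j$ is $2G_j\bar y=F_j$. The hub satisfies its own equation up to the force
\[
i\chi'Y-\chi(1-\chi^2)|Y|^2Y .
\]
This force has $H^1$ norm $O(c)$ and is supported in two unit intervals.

Apply the same construction to each of its two pieces, with $c^{1/2}$ in place of $c$. The analogue of \eqref{hyp} holds when $c$ is small. The new hubs have size $O(c^{1/2})$, are supported in intervals of length three, and need forces of $H^1$ norm $O(c^{1/2})$.

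Apply the construction a last time, with $c^{1/4}$ in place of $c$ and with $\chi\equiv1$. This is allowed because the spokes now have compact support, so that $|\Psi|_\R$ is small. No force remains, and the last two steps add mass $O(c^{1/4})$. For the final assertion take $c=\cF^{1/3}$.
\end{proof}

The lemma leaves the existing unknowns unchanged. We can therefore split a force into finitely many pieces and treat each piece separately.

\section{Dynamics}\label{sec.dyn}

\begin{definition}
Let $f,g$ be smooth. A \emph{transition} from $f$ to $g$ is a solution of a network, with $u$ defined on an interval $[0,T]$ and the other unknowns on $\R$, such that
\begin{itemize}
\item $u(0)=f$ and $u(T)=e^{i\varphi}g$ for some real $\varphi$;
\item in every channel with a low spoke, $y=G=0$ outside $(0,T)$.
\end{itemize}
Its \emph{cost} is $h(0)$. The infimum of the costs is denoted by $\cost(f,g)\in[0,\infty]$.
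\end{definition}

The second condition means that, outside $(0,T)$, the other unknowns neither see $u$ nor act on it. Transitions can therefore be concatenated by taking the union of their networks and using gauge invariance. They can also be reversed by conjugating and changing the sign of time. Hence
\begin{align}\label{tri}
\cost(f,f'')\le\cost(f,f')+\cost(f',f''),\qquad \cost(\bar g,\bar f)=\cost(f,g)\quad\text{if }M(f)=M(g).
\end{align}
Any solution of \eqref{wick} is a transition of cost zero.

\subsection{Landing on a Standing Wave}

\begin{proposition}\label{land}
Let $\phi$ be a standing wave. If the functions $f_j$ are smooth, bounded in $H^1$, and converge to $\phi$ in $L^2$, then $\cost(f_j,\phi)\to0$.
\end{proposition}

Convergence in $\mathcal A$ is not assumed, so we cannot remove $f_j-\phi$ in unit time. We damp it instead, more slowly at higher frequencies.

\begin{proof}
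Let $\delta=\|f_j-\phi\|_0$, $\kappa=1/400$ and $\Gamma=A\langle D\rangle^{-4\kappa}$, with $A$ to be chosen. Given a large $T$, let $\chi$ be a cutoff supported in $[1,T+1]$ and equal to one on $[2,T]$. Write $u=e^{-i\omega t}(\phi+w)$ and solve \eqref{wick} from $f_j$ with the force $F=-i\chi e^{-i\omega t}\Gamma w$. Then
\[
iw_t=-\Delta w+Vw+\phi^2\bar w-4\phi\re\!\int\!\bar\phi w+\mathcal Q(w)-i\chi\Gamma w .
\]
Here $V$ is smooth and real, and $\|\mathcal Q(w)\|_s\le Ca\|w\|_s$ with $a=\|w\|_{L^\infty}+\|w\|_{L^\infty}^2$.

\emph{Step 1: decay.} Let $s\in\{0,1,5\}$ and $w_s=\langle D\rangle^sw$. Commutators with smooth functions gain one derivative, so
\[
\frac d{dt}\|w\|_s^2=2\im\int\phi^2\bar w_s^2-2A\chi\|w\|_{s-2\kappa}^2+O\big(\|w\|_{s-1/2}^2+a\|w\|_s^2\big).
\]
Define
\[
y_s=\|w\|_s^2+\re\int\bar\phi^2w_s\,(R^2-\Delta)^{-1}w_s .
\]
For large $R$ this is comparable to $\|w\|_s^2$. In the derivative of the correction, the Laplacian contributes $-2\im\int\phi^2\bar w_s^2+O_R(\|w\|_{s-1/2}^2)$. The damping contributes at most $CA\chi R^{-1}\|w\|^2_{s-2\kappa}$. The other terms obey the error bound above. Fixing $R$ large, we obtain
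\begin{align}\label{ys}
\dot y_s\le(C_0-A\chi)\|w\|_{s-2\kappa}^2+Ca\,y_s,
\end{align}
with $C_0$ independent of $A$. We take $A=C_0+1$.

Work on an interval $[0,T']\subset[0,T+3]$ on which $\int a\le1$. By \eqref{ys}, $w$ is bounded in $L^\infty_tH^1\cap L^2_tH^{1-2\kappa}$, uniformly in $j$ and $T$. By interpolation, $\|w\|_0^{2+4\kappa}\le C\|w\|_{-2\kappa}^2$. Using this in \eqref{ys} with $s=0$ gives
\begin{align}\label{decay}
\|w(t)\|_0\le C(\delta^{-1/100}+t)^{-100}\le C\delta^{1/2}\langle t\rangle^{-50}.
\end{align}
By \eqref{prod} and \eqref{str}, on unit intervals $\|w\|_{L^4_tL^\infty_x}\le C\sup\|w\|_{3/4}\le C\sup\|w\|_0^{1/4}$. Hence $\int a\le C\delta^{1/8}$. For small $\delta$, a continuity argument extends all these bounds to $[0,T+3]$. Also $\|w(t)\|_5\le C\|w(0)\|_5$.

\emph{Step 2: cost of the damping.} Split $F$ by a dyadic partition of unity in time. On the piece where $t$ is comparable to $W=2^l$, split it again into the modes $|\xi|\le W$ and $|\xi|>W$. The derivative of $e^{i(|\xi|^2-\omega)t}w_\xi$ is bounded by $A|w_\xi|+|(\cN(\phi+w)-\cN(\phi))_\xi|$. So $\|F_\xi\|_*$ can be estimated with \eqref{prod}.

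For $|\xi|\le W$, cut the time interval into $O(W)$ pieces of bounded length. On each of them the Cauchy--Schwarz inequality gives
\[
\cF\le CW\sup\|w\|_{1/2}\le C\delta^{1/4}W^{-24}.
\]
By the last part of Lemma \ref{force}, these pieces together cost at most $C\delta^{1/48}W^{-1}$.

For $|\xi|>W$, keep the whole interval $J$. Since $\sum\langle\xi\rangle^{-4\kappa}|g_\xi|\le C\|g\|_{1-7\kappa/2}$, interpolation between \eqref{decay} and the bound in $L^2_tH^{1-2\kappa}$ gives
\[
\cF\le C\|w\|_{L^2(J;H^{1-3\kappa})}\le C(\delta/W)^{\kappa/2}.
\]
Moreover $|u_\xi|_{J'}\le C$ because $\phi$ is smooth, and $|S|_{J'}+|F_\xi|_{J'}\le C\delta^{1/2}W^{-49}$. Thus \eqref{hyp} holds with $c=(\delta/W)^{\kappa/4}$, and this piece costs at most $C(\delta/W)^{\kappa/16}$. Summing over $W$, the damping costs at most $C\delta^{\kappa/16}$, uniformly in $T$.

\emph{Step 3: exact arrival.} For fixed $j$, interpolation shows that $\sup_{[T,T+3]}\|w\|_4\to0$ as $T\to\infty$. Multiply $w$ by a cutoff that passes from one to zero in $[T+1,T+2]$. This requires a further force, supported in that interval, with
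\[
\cF\le C\|F\|_{H^1_tH^2_x}\le C\sup_{[T,T+3]}\|w\|_4 .
\]
Its cost tends to zero as $T\to\infty$. At time $T+3$ the solution is a phase multiple of $\phi$.
\end{proof}

\subsection{Cooling}

\begin{proposition}\label{cool}
For every smooth $f\neq0$ there is a standing wave $\phi$ with $M(\phi)=M(f)$, $E(\phi)\le E(f)$ and $\cost(f,\phi)=0$.
\end{proposition}

\begin{proof}
Let $m>0$ be small and $\lambda_0=4(E(f)+1)/m$. The other parameters are a finite set $\Xi\subset\Lambda$, numbers $\lambda_1,D_1,D_2>\lambda_0$, and an integer $n$. In Steps 1, 2 and 5, constants depend only on $f$ and $\gamma$.

\emph{Step 1: the network.} We use the following stars, with one channel in each for every $\xi\in\Xi$.
\begin{itemize}
\item A hub $P$, with spokes $u_\xi$ and load pairs $(v_\xi,q_\xi)$.
\item A hub $P'$, with spokes $v_\xi$ and load pairs $(v'_\xi,q'_\xi)$.
\item $n$ identical stars, each with hub $p$, spokes $v'_\xi$ and gases $b_\xi$.
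\end{itemize}
The modes $v_\xi$ and $v'_\xi$ have frequencies $D_1$ and $D_2$, and the other high modes have frequency zero. Each gas lives on two copies of $[\lambda_0,\lambda_1]$, with $\nu=\lambda/2$.

The gases do the cooling. Taking $n$ large makes their interaction with each other weak. The first two stars transmit the signal, and will let us disconnect $u$ exactly.

At $t=0$ take
\[
u=f,\quad P=P'=v_\xi=v'_\xi=0,\quad q_\xi=q'_\xi=\sqrt{m/|\Xi|},\quad p=\sqrt{m/n}.
\]
Let $b_\xi$ equal $\sigma$ on the first copy and $i\sigma$ on the second, with $\sigma>0$ so small that all the gases together have mass at most $m$. As long as $P=0$, every $G$ vanishes and $u$ evolves freely. To switch the device on, add the force $i\sqrt m\,\chi'(t)$ to the equations of $P$ and $P'$, where $\chi$ increases smoothly from $0$ to $1$ in $[1,2]$.

\emph{Step 2: bounds for all time.} Write $b_\xi(t)=\alpha b_\xi(0)+\beta\bar b_\xi(0)$, where
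\[
i\dot\alpha=\tfrac\lambda2\alpha+2\Psi\bar\beta,\qquad i\dot\beta=\tfrac\lambda2\beta+2\Psi\bar\alpha,\qquad |\alpha|^2-|\beta|^2=1 .
\]
The choice of $b_\xi(0)$ gives
\[
N_\xi:=n\big(\|b_\xi(t)\|_{L^2}^2-\|b_\xi(0)\|_{L^2}^2\big)=4n\sigma^2\int_{\lambda_0}^{\lambda_1}|\beta|^2d\lambda\ge0 .
\]
Put $\Theta'_\xi=N_\xi+|v'_\xi|^2$ and $\Theta_\xi=\Theta'_\xi+|v_\xi|^2$, and let $\Theta'$ and $\Theta$ be their sums over $\Xi$. Differentiation shows that
\begin{gather*}
|q_\xi|^2=\frac m{|\Xi|}+\Theta_\xi,\qquad |q'_\xi|^2=\frac m{|\Xi|}+\Theta'_\xi,\\
n|p|^2=m-\sum N_\xi,\qquad M(u)=M(f)-\Theta .
\end{gather*}
It also shows that $\frac d{dt}(|P|^2+\Theta)=2\sqrt m\chi'\re P$, and likewise for $|P'|^2+\Theta'$. These two quantities are therefore at most $m$, and $h\le Cm$.

It follows that $\dot P=\sqrt m\chi'+O(m)$, and likewise for $P'$. So both quantities equal $m(1+O(\sqrt m))$ for $t\ge2$. The force changes $\mathcal H$ by $O(m^{3/2})$, and the quartic terms of \eqref{ham} that contain high unknowns are $O(m^{3/2})$. Consequently
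\begin{align}\label{energy}
E(u)+\lambda_0\sum N_\xi+D_1\sum|v_\xi|^2+D_2\sum|v'_\xi|^2\le E(f)+Cm .
\end{align}
The solution is thus global and smooth. By the choice of $\lambda_0$ we have $\Theta\le m/4$. This is the essential point: for all $t\ge2$, the numbers $|P|^2$, $|P'|^2$ and $n|p|^2$ lie in $[m/2,m]$.

\emph{Step 3: entropy.} In each gas channel, $|G|\le Cm/n$ and $|\Psi|\le Cn^{-1/2}$. The ratio $w=\bar\beta/\alpha$ satisfies
\[
\dot w=i\lambda w+2i\bar\Psi+2i\Psi w^2,\qquad w(0)=0,\qquad \frac d{dt}\log|\alpha|=2\im(\Psi w).
\]
For $\im\lambda\ge0$ this Riccati equation preserves the closed unit disc. So $w$ extends holomorphically to the upper half plane, with $|w|\le Cn^{-1/2}/\im\lambda$. Let $w_1$ solve the same equation without the quadratic term. Then, uniformly in $t$,
\[
|w-w_1|\le Cn^{-3/2}(\im\lambda)^{-3}.
\]

Let $k$ be a Schwartz function with $\widehat k>0$ on $(\lambda_0,\lambda_1)$ and $\widehat k=0$ elsewhere. Stokes' formula, applied to an almost analytic extension of $\widehat k^2$, gives $\big|\int\widehat k^2(w-w_1)\,d\lambda\big|\le C_kn^{-3/2}$. For real $\lambda$ we have $\frac d{dt}|w_1|^2=4\im(\Psi w_1)$. Hence
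\[
\int\widehat k^2\log|\alpha(T)|\,d\lambda=2\int\widehat k^2\,\Big|\int_0^Te^{i\lambda t}\Psi\,dt\Big|^2d\lambda+O_k(Tn^{-2}).
\]
The left side is bounded in $T$, because $N_\xi$ is. By Plancherel's theorem,
\[
\limsup_{T\to\infty}\frac1T\int_0^T|k*(\sqrt n\,\Psi)|^2dt\le\frac{C_k}n .
\]
So there are times $t_n\to\infty$ such that $k*(\sqrt n\,\Psi)(t_n+\cdot)\to0$ in $L^2_{\rm loc}$, for all $\xi\in\Xi$.

\emph{Step 4: four limits.} By \eqref{energy}, the time translates of $u$ are bounded in $H^1$ and Lipschitz in $H^{-1}$, uniformly in all parameters. They are thus precompact in $C_{\rm loc}(\R;L^r)$ for every finite $r$. We pass to subsequences without mention.

First translate by $t_n$ and let $n\to\infty$. The force of the gases on $v'_\xi$ is $2nG\bar p=O(n^{-1/2})$. The function $\sqrt n\,p$ converges to a nonzero constant, and $\sqrt n\,\Psi=\sqrt n\,p\,v'_\xi+O(n^{-1/2})$. We obtain a solution on $\R$ of the network formed by the first two stars, with $k*v'_\xi=0$.

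Next let $D_2\to\infty$. Then $v'_\xi\to0$ uniformly, and the other high modes are uniformly Lipschitz. Convolving the equation
\[
i\dot v'_\xi=D_2v'_\xi-|v'_\xi|^2v'_\xi+2v_\xi P'\bar q'_\xi
\]
with $k$ shows that $k*(v_\xi P'\bar q'_\xi)\to0$. In the limit, $P'\bar q'_\xi$ is a nonzero exponential of frequency $O(m)$. So the spectrum of the limiting $v_\xi$ avoids $(\lambda_0+1,\lambda_1-1)$.

Now let $D_1\to\infty$ and repeat this argument with the equation of $v_\xi$. We get a solution of \eqref{wick} on $\R$ such that, for $\xi\in\Xi$, the spectrum of $u_\xi$ avoids $(\lambda_0+2,\lambda_1-2)$.

Finally let $\lambda_1\to\infty$ and let $\Xi$ exhaust $\Lambda$. The limit has spectrum in $(-\infty,\lambda_0+2]$. By Theorem \ref{liou} it equals $e^{-i\omega t}\phi_m$, where $\phi_m$ is a standing wave with
\[
|M(\phi_m)-M(f)|\le m,\qquad E(\phi_m)\le E(f)+Cm .
\]
A diagonal argument gives a sequence of choices of all the parameters, with $m$ fixed, and of times $\tau_j\to\infty$, along which
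\begin{align}\label{diag}
u(\tau_j)\to\phi_m\ \text{ in }L^2,\qquad \sup_t\sum_\xi\langle\xi\rangle^2|v_\xi|\to0 .
\end{align}

\emph{Step 5: switching off.} Mark the solution constructed so far with a superscript $0$. Let $\chi_1$ decrease from one to zero in $[\tau_j,\tau_j+1]$. For $t\ge\tau_j$, prescribe $z=\chi_1z^0$ when $z$ is $P$, $P'$ or some $v_\xi$, and solve the remaining equations. The high mass stays $O(m)$. The force on $u$ tends to zero in $H^1$ by \eqref{diag}. By the energy identity and \eqref{stab}, $u(\tau_j+2)$ is bounded in $H^1$ and converges in $L^2$ to a phase multiple of $\phi_m$.

Each prescribed mode needs the force $i\chi_1'z^0+\chi_1\mathcal C_z^0-\mathcal C_z$, where the cubic terms are
\begin{gather*}
\mathcal C_P=-|P|^2P+2\sum v_\xi q_\xi\bar u_\xi,\qquad \mathcal C_{P'}=-|P'|^2P'+2\sum v'_\xi q'_\xi\bar v_\xi,\\
\mathcal C_{v_\xi}=-|v_\xi|^2v_\xi+2u_\xi P\bar q_\xi+2v'_\xi q'_\xi\bar P' .
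\end{gather*}
Every term contains a prescribed factor. So the contribution of each term to the force is supported in $[\tau_j,\tau_j+1]$.

Consider the functions $e^{i\nu_zt}z$ and their first derivatives. For $z=u_\xi$ they are $O(1)$ in $\ell^2_\xi$. For $z=v_\xi,q_\xi,v'_\xi,q'_\xi$ they are $O(\sqrt m)$ in $\ell^2_\xi$, and for $z=P,P'$ they are $O(\sqrt m)$. Estimate each contribution after removing its linear frequency, and use the Cauchy--Schwarz inequality in $\xi$. For the sum in $\mathcal C_P$, remove only the frequency $D_1$ and use \eqref{diag}; use \eqref{diag} also for $\chi_1'v_\xi^0$. The forces split in this way into four families, each with $\cF\le C\sqrt m$. The force of Step 1 obeys the same bound.

Lemma \ref{force} removes all these forces at a cost $O(m^{1/24})$. The channels with low spokes have $P=v_\xi q_\xi=0$ for $t\le1$ and for $t\ge\tau_j+1$. We have therefore built a transition from $f$ to $u(\tau_j+2)$. By Proposition \ref{land} and \eqref{tri},
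\[
\cost(f,\phi_m)\le Cm^{1/24}.
\]
As $m\to0$, a subsequence of the $\phi_m$ converges to a standing wave $\phi$. One more application of Proposition \ref{land} gives $\cost(f,\phi)=0$.
\end{proof}

\section{Conclusion}\label{sec.con}

We first repeat the cooling until it can go no further.

\begin{proposition}\label{ground}
Let $f\ne0$ be smooth, with mass $L$. There is a standing wave $\phi$ of mass $L$ with $\cost(f,\phi)=0$ and $\sum|\xi|^2|\phi_\xi|^2\le3L^2$. If $L<1/3$, then $\phi$ is constant.
\end{proposition}

\begin{proof}
The standing waves of mass $L$ are the critical points of $E$ on the sphere $M=L$. Near each of them, Lyapunov--Schmidt reduction identifies the critical set with a finite dimensional real analytic set. Such a set is locally connected by piecewise analytic arcs, and $E$ is constant along these arcs. By compactness, there are only finitely many critical values below any level.

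Among the standing waves of mass $L$ with $\cost(f,\phi)=0$, which exist by Proposition \ref{cool}, choose one of least energy. We claim that the second variation of $E$ on the sphere is nonnegative at $\phi$.

If it is not, there are functions $g_j\to\phi$ in $C^\infty$, of mass $L$, with $E(g_j)<E(\phi)$. Proposition \ref{land} for $\bar\phi$ and \eqref{tri} give $\cost(\phi,g_j)\to0$. Proposition \ref{cool} gives standing waves $\phi_j$ with $\cost(g_j,\phi_j)=0$ and $E(\phi_j)<E(\phi)$. A subsequence converges to a standing wave $\phi'$, and $E(\phi')<E(\phi)$ because the critical values are finite in number. Since $\cost(\phi_j,\phi')\to0$, we get $\cost(f,\phi')=0$. This contradicts the choice of $\phi$.

Write $-\Delta\phi+|\phi|^2\phi=\mu\phi$. Test the second variation on a constant $v$ with $|v|=1$ and $\re\int\bar v\phi=0$. This gives
\[
0\le\int\big(|\phi|^2-\mu+2(\re\bar v\phi)^2\big)\le3L-\mu .
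\]
Pairing the equation with $\phi$ gives $\sum|\xi|^2|\phi_\xi|^2\le\mu L\le3L^2$. Pairing it with $-\Delta\phi$ gives $\sum|\xi|^4|\phi_\xi|^2\le\mu\sum|\xi|^2|\phi_\xi|^2$. Every nonzero $\xi$ has $|\xi|\ge1$, so $\phi$ is constant when $3L<1$.
\end{proof}

This is the only place where the bound $1/3$ is used. We now let $\gamma$ vary.

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Let $\mathcal D$ be the set of nonzero trigonometric polynomials with coefficients in $\mathbb Q(i)$. Let $\psi_f$ be the solution of \eqref{nls} with datum $f$, and put $Y_T=C([0,T];L^2)\cap L^4([0,T]\times\T^2)$. For $f,g\in\mathcal D$ and $j\in\mathbb N$, consider two conditions on $\gamma$. The first is imposed only when $M(f)<1/3$.
\begin{itemize}
\item[(A)] There are a smooth solution $\psi$ and $T>j$ such that
\[
\|\psi-\psi_f\|_{Y_j}<1/j,\qquad \big\|\psi(T)-\sqrt{M(f)/M(g)}\,g\big\|_{L^2}<1/j .
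\]
\item[(B)] There are a smooth solution $\psi$ and $T>0$ such that
\[
\|\psi(0)-f\|_{L^2}<1/j,\qquad \sum_{|k|\le j}|\widehat\psi(T,k)|^2<1/j .
\]
\end{itemize}
A solution with fixed smooth datum depends continuously on $\gamma$, so both conditions are open. We show that each holds at values arbitrarily close to any rational $\gamma\ge1$.

For (A), follow \eqref{wick} from $f$ for time $j$. Then pass to the constant $\sqrt{M(f)}$, wait there, and pass to the normalized $g$. By Proposition \ref{ground} and \eqref{tri}, this is a transition of arbitrarily small cost, and its duration $T$ can be made arbitrarily long. Add a hub without spokes, of mass at most $\pi/T$, chosen so that $e^{-2iM_{\rm tot}T}$ cancels the phase of the final state. Theorem \ref{approx} now gives (A).

For (B), apply Proposition \ref{ground} and Theorem \ref{approx} to $e^{ik_0\cdot x}f$, with $|k_0|$ large. The standing wave obtained has mass at most $3M(f)^2(|k_0|-j)^{-2}$ in the modes $|k-k_0|\le j$. A Galilean transformation by $-k_0$ gives (B).

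Let $\mathcal G$ be the intersection of these countably many dense open sets. Theorem \ref{main2} and part (1) of Theorem \ref{main} follow from the density of $\mathcal D$.

For part (2), fix $\gamma\in\mathcal G$, and let $(g_l)$ be a sequence of normalized elements of $\mathcal D$ that is dense in the unit sphere of $L^2$. Start from any smooth solution $\psi^{(1)}$ with mass in $(0,1/3)$. Put $T_1=1$ and let $\varepsilon$ be small. Given $\psi^{(l)}$ and $T_l$, approximate $\psi^{(l)}(0)$ in $H^2$ by an element of $\mathcal D$, and apply (A) with $j$ large. This produces a smooth solution $\psi^{(l+1)}$ and a time $T_{l+1}>T_l+1$ with
\[
\|\psi^{(l+1)}-\psi^{(l)}\|_{Y_{T_l}}<2^{-l}\varepsilon,\qquad \big\|\psi^{(l+1)}(T_{l+1})-M(\psi^{(l)})^{1/2}g_l\big\|_{L^2}<2^{-l}.
\]
The masses stay in a compact subset of $(0,1/3)$. The sequence converges in every $Y_T$ to a solution $\psi$ of constant mass, with $\|\psi(0)-\psi^{(1)}(0)\|_{L^2}\le\varepsilon$. Since $\psi(T_{l+1})-M(\psi)^{1/2}g_l\to0$ in $L^2$, its orbit is dense in its sphere.
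\end{proof}

\appendix
\section{Proof of the Liouville Theorem}\label{appA}

We prove Theorem \ref{liou}. Multiply $u$ by an exponential in time, so that the product $U$ has spectrum contained in $(-\infty,0]$ and containing $0$. The mass is constant. So with $V=\bar U$ and some real $\mu$,
\begin{align}\label{UV}
iU_t+\Delta U+\mu U=U^2V,\qquad -iV_t+\Delta V+\mu V=UV^2 .
\end{align}
We must show that $U$ does not depend on $t$.

\emph{Step 1: analyticity.} The symbol $|\xi|^2-\lambda$ of $-i\partial_t-\Delta$ is comparable to $|\xi|^2+|\lambda|$ on a parabolically homogeneous neighborhood of $\{\lambda\le0\}\setminus\{0\}$. Let $\eta$ be a smooth homogeneous cutoff to that neighborhood. Let $\Pi$ be a smooth cutoff to $|\xi|^2+|\lambda|\le R^2$, and let $\mathcal K$ be the multiplier $(1-\Pi)\eta/(|\xi|^2-\lambda)$. Then
\begin{align}\label{fix}
U=\Pi U+\mathcal K(\mu U-U^2V),\qquad V=\overline{\Pi U}+\bar{\mathcal K}(\mu V-UV^2).
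\end{align}
The dyadic piece of the kernel of $\mathcal K$ at parabolic frequency $\rho$ has norm $O(\rho^{-2})$ in $L^1_{t,x}$ and $O(\rho^{-1})$ in $L^1_tL^2_x$. Since $U^2V\in L^\infty_tL^2_x$, the function $U$ is bounded and continuous. Also $\|\mathcal K\|_{L^\infty\to L^\infty}=O(R^{-2})$.

Fix $R$ large and regard $\Pi U$ and $\overline{\Pi U}$ as given. Then \eqref{fix} is a contraction on a ball of bounded continuous functions that contains $(U,V)$. The given terms are band limited, so their translates depend holomorphically on a small complex shift in $(t,x)$. So does the fixed point, and for real shifts it is the translate of $(U,V)$. Hence $U$ and $V$ extend to bounded holomorphic functions on $\{|\im t|<\sigma\}\times\Omega$, for some $\sigma>0$ and a connected complex neighborhood $\Omega$ of $\T^2$.

By the spectral condition, $U$ extends to a bounded holomorphic function on $\mathbb H\times\Omega$, where $\mathbb H=\{\im t>-\sigma\}$. After shrinking $\sigma$ and $\Omega$, the same is true of $F=iU_t+\Delta U+\mu U$. Therefore $V=F/U^2$ is meromorphic on $\mathbb H\times\Omega$, and \eqref{UV} holds there.

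\emph{Step 2: no poles over the real torus.} Suppose that an irreducible component $Z$ of the polar set of $V$ meets $\mathbb H\times\T^2$. Near a generic point of $Z$, write $Z=\{\varphi=0\}$ with $d\varphi\neq0$. There $U=\varphi^jU_0$ and $V=\varphi^{-l}V_0$, with $j\ge0$, $l\ge1$ and $U_0V_0\ne0$. By \eqref{UV},
\begin{align}\label{quot}
UV-\mu=\frac{iU_t+\Delta U}U=\frac{-iV_t+\Delta V}V .
\end{align}
Let $Q=\varphi_{x_1}^2+\gamma^2\varphi_{x_2}^2$. The coefficients of $\varphi^{-2}$ in the two quotients are $j(j-1)Q$ and $l(l+1)Q$. If $Q\ne0$, then $UV$ has a double pole. So $l=j+2$ and $j(j-1)=(j+2)(j+3)$, which is impossible.

Thus $Q=0$ on $Z$. By irreducibility, $Z$ is tangent to one of the constant vector fields $\partial_{x_1}\pm i\gamma\partial_{x_2}$, and is invariant under its local flow. Near each of its points, $Z$ is therefore a cylinder over an analytic curve in the variables $t$ and $x_1\pm ix_2/\gamma$. The second variable is a local complex coordinate on the real torus, so $Z\cap(\mathbb H\times\T^2)$ is locally this curve.

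The projection of $Z\cap(\mathbb H\times\T^2)$ to $\mathbb H$ is closed, because $\T^2$ is compact. It is nonempty and omits the real axis, so it is not open. By the open mapping theorem, $t$ is constant on some branch of one of the curves. Hence $Z=\{t=t_0\}$.

Now take $\varphi=t-t_0$. The two quotients in \eqref{quot} have residues $ij$ and $il$, so $j=l$. But then $UV$ has no pole along $Z$, although its residue is $il\neq0$. This contradiction shows that $V(\cdot,x)$ is holomorphic on $\mathbb H$ for every real $x$.

\emph{Step 3: conclusion.} For each integer $r\ge1$, there is a Schwartz function $k_r$ with spectrum in $(-1/r,1/r)$ such that $(k_r*U)(0,x)$ does not vanish identically. This function of $x$ is real analytic. So for almost every $x$, the spectrum of $U(\cdot,x)$ contains $0$. For such $x$, the bounded function $U(\cdot,x)$ has mean type zero in the upper half plane, by the Paley--Wiener theorem.

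Consequently $V(\cdot,x)=F/U^2$ is of bounded type, with nonpositive mean type. It is holomorphic on the closed upper half plane and bounded on the real axis. A function with these properties is bounded in the half plane \cite[Chapter 1]{dB}. Being the conjugate of $U(\cdot,x)$ on the real axis, it also has a bounded holomorphic extension to the lower half plane. It is therefore constant, and $U$ does not depend on $t$. \qed

\end{document}
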